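\documentclass[reqno]{amsart}
\usepackage[UKenglish]{babel}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,enumerate,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\nn}{\mathfrak{n}}
\newcommand{\Lr}{\mathcal{L}_{\mathrm{r}}}
\newcommand{\Lor}{\mathcal{L}_{\mathrm{or}}}
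\newcommand{\ol}[1]{\overline{#1}}
\DeclareMathOperator{\ch}{char}

\title{Definable valuations on $n$-dependent fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study definable valuations on fields that are $n$-dependent for some $n$. We show that an infinite $n$-dependent field with small absolute Galois group is separably closed, is real closed or admits a non-trivial definable henselian valuation, that all of its definable valuations are henselian, and that it is NIP as a pure field. For such fields, this proves the conjecture of Chernikov and Hempel and the $n$-dependent form of Shelah's conjecture. In characteristic $0$, the first two conclusions need only a much weaker condition on power classes. Together with $n$-dependence, this condition characterises the almost real closed fields among the formally real ones. The main tool is an automatic continuity theorem for definable characters of the multiplicative group.
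\end{abstract}

\maketitle

\section{Introduction}

Much of the model theory of fields is concerned with recovering valuations and orderings from first-order structure. The strongest expectations concern fields that are combinatorially tame. According to a conjecture attributed to Shelah, an infinite NIP field is separably closed, is real closed or carries a non-trivial henselian valuation definable in the language of rings $\Lr$. Its companion, the henselianity conjecture, says that every NIP valued field is henselian (see \cite{AJ,HHJ}). Chernikov and Hempel \cite[Conjecture~1.1]{CH} have conjectured that no new fields appear when NIP is weakened to $n$-dependence, which only forbids coding the random $(n+1)$-uniform hypergraph: \emph{every $n$-dependent pure field is NIP}. For the $n$-dependent form of Shelah's conjecture, see \cite{Boi2}.

Johnson \cite{JohnsonVI} proved the first two conjectures for fields of finite dp-rank. Infinite stable fields are known to be separably closed if they have small absolute Galois group \cite{Poizat}, have positive characteristic \cite{CFTY} or are strongly dependent \cite{JY}. Much less is available for $n\geq 2$. Hempel \cite{Hempel} excluded Artin--Schreier extensions and, extending work of Duret \cite{Duret}, PAC fields that are not separably closed. Chernikov and Hempel \cite{CH} proved henselianity in positive characteristic, and Boissonneau \cite{Boi1,Boi2} reduced the study of henselian valued fields to that of their residue fields. None of these results for $n\geq2$ constructs a valuation on a field that is not already given with one.

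In this work, we construct such valuations for every $n$, assuming that the field $K$ satisfies one of the following conditions.
\begin{itemize}
\item[(S)] For every finite separable extension $L/K$ and every prime $\ell\neq\ch K$, the group $L^\times/L^{\times\ell}$ is finite.
\item[(R)] We have $\ch K=0$, and for every finite extension $L/K$ and every prime $\ell$ there is $N\in\N$ such that for no $s\in L$ the elements $s+1,\ldots,s+N$ represent $N$ distinct classes of $L^\times/L^{\times\ell}$.
\end{itemize}
By Kummer theory, (S) holds whenever the absolute Galois group of $K$ is \emph{small}, i.e., $K$ has only finitely many separable extensions of each degree. In characteristic $0$, (S) implies (R). Condition (R) is necessary for the conjectured classification, since every field of characteristic $0$ occurring in it satisfies (R) (see Remark~\ref{rmk:necessary}). We do not settle the conjectures for fields satisfying neither condition.

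Our starting point is the work of Dittmann, Jahnke, Krapp and Kuhlmann \cite{DJKK} on definability in the language of ordered rings $\Lor$. They exhibit $\Lor$-definable convex valuations that are neither henselian nor $\Lr$-definable, and they show that no such valuations exist on \emph{almost real closed} fields, i.e., fields having a henselian valuation with real closed residue field. The conjectures above predict that every $n$-dependent ordered field is almost real closed (cf.\ \cite{KKL} for the strongly NIP case). We show that this is the case precisely when (R) holds (see Corollary~\ref{cor:real}).

The plan of obtaining a valuation from a subgroup $K^{\times\ell}$ of finite index was pursued for NIP fields by Dupont, Hasson and Kuhlmann \cite{DHK}. For $n\geq 2$, neither the absoluteness of connected components nor Shelah's theorem on externally definable sets is at our disposal. Instead, we evaluate the character $K^\times\to K^\times/K^{\times\ell}$ on polynomial expressions with random integer coefficients. We show that it either codes all finite hypergraphs or is continuous for finitely many valuations. This resembles the dichotomy between structured and uniform multiplicative functions on the integers (cf.~\cite{FH}).

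The paper is organised as follows. Section~\ref{sec:prelims} collects notation and the results that we quote. In Section~\ref{sec:adelic} we show that, in an $n$-dependent field, the integer points of a definable set are described up to measure zero by their size and their congruence classes (see Proposition~\ref{prop:adelic}). Thus a definable character is unchanged by small perturbations of a random linear form. Section~\ref{sec:forms} extends this to forms such as products of random linear forms (see Proposition~\ref{prop:forms}). In Section~\ref{sec:continuity} we deduce the automatic continuity theorem (Theorem~\ref{thm:continuity}). A second application of that theorem, in Section~\ref{sec:independent}, rules out independent valuations and so yields a definable one (see Theorem~\ref{thm:existence}). In Section~\ref{sec:henselian} we put these results together to obtain our main theorem.\footnote{It is proved below as Theorem~\ref{thm:main}.}

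\begin{thmx}[Main Theorem]
Let $K$ be an infinite $n$-dependent field, possibly with additional structure, satisfying \textup{(S)} or \textup{(R)}. Then the following hold:
\begin{enumerate}[(i)]
\item Every definable valuation on $K$ is henselian.
\item $K$ is separably closed, is real closed or admits a non-trivial $\Lr$-definable henselian valuation.
\item If $K$ is formally real, then it is almost real closed.
\item If $K$ satisfies \textup{(S)}, then it admits a henselian valuation with finite, separably closed or real closed residue field, and it is NIP as a pure field.
\end{enumerate}
\end{thmx}

\section{Preliminaries}\label{sec:prelims}

For a valuation $v$ on a field $K$, we denote the valuation ring by $\OO_v$, its maximal ideal by $\MM_v$ and the residue field by $Kv$. Our reference for valuation theory is \cite{EP}. Given non-trivial valuations $v_1,\ldots,v_m$, a \emph{$(v_1,\ldots,v_m)$-neighbourhood} is a subset of $K$ containing $\{x\mid v_i(x)>\gamma_i\text{ for all }i\}$ for some values $\gamma_i$. This notion does not change if we keep only one valuation from each dependence class. For pairwise independent valuations, we freely use the Approximation Theorem \cite[Theorem~2.4.1]{EP}.

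A formula $\varphi(x;y_1,\ldots,y_n)$ is \emph{$n$-dependent} if for some $t\in\N$ there are no sets $B_1,\ldots,B_n$ of $t$ tuples each such that every subset of $B_1\times\cdots\times B_n$ is cut out by an instance $\varphi(a;y_1,\ldots,y_n)$. A structure is $n$-dependent if all formulas are; NIP is the case $n=1$. This property is preserved under elementary extensions and interpretations. Fields may carry additional structure unless they are called pure, and `definable' means definable with parameters in the given structure.

\begin{fact}\label{fact:ndep}
Let $K$ be an infinite $n$-dependent field.
\begin{enumerate}[(i)]
\item\label{fact:ndep:1} If $\ch K=p>0$, then $K$ has no Galois extension of degree $p$ \cite[Theorem~6.3]{Hempel}.
\item\label{fact:ndep:2} If $\ch K>0$, then any two definable valuations on $K$ are comparable \cite[Section~3]{CH}.
\item\label{fact:ndep:3} If $v$ is a henselian valuation on $K$ and the pure field $Kv$ is NIP, then the pure valued field $(K,v)$ is NIP \textup{(}combine \cite[Theorem~1.2]{Boi1} with \cite[Theorem~5.1]{AJ}\textup{)}.
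\end{enumerate}
\end{fact}

\begin{fact}\label{fact:def}
Let $(K,v)$ be a valued field.
\begin{enumerate}[(i)]
\item\label{fact:def:1} Let $\ell\neq\ch Kv$ be a prime such that $K$ contains a primitive $\ell$-th root of unity, and $\sqrt{-1}$ if $\ell=2$. If $v$ is non-trivial and $1+\MM_v\subseteq K^{\times\ell}\neq K^\times$, then $K$ admits a non-trivial $\emptyset$-$\Lr$-definable valuation.
\item\label{fact:def:2} If $v$ is henselian and $Kv$ is neither separably closed nor real closed, then $v$ has an $\Lr$-definable refinement \cite[Proposition~6.3]{DJKK}.
\end{enumerate}
\end{fact}

In part \eqref{fact:def:1}, the valuation $v$ is $\ell$-henselian (see \cite{Koenigsmann}). Hence the canonical $\ell$-henselian valuation is non-trivial, and it is definable by the Main Theorem of \cite{JK}.

\begin{lemma}\label{lem:residue}
Conditions \textup{(S)} and \textup{(R)} pass to finite separable extensions. Moreover, \textup{(S)} passes to all residue fields, and \textup{(R)} passes to residue fields of characteristic $0$.
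\end{lemma}

\begin{proof}
The first assertion is clear. By lifting a minimal polynomial, we can write any finite separable extension of $Kv$ as $Lw$ for a finite separable extension $(L,w)$ of $(K,v)$. Units of $\OO_w$ whose residues are distinct modulo $\ell$-th powers are themselves distinct modulo $L^{\times\ell}$. This gives both remaining assertions.
\end{proof}

We treat all characteristics at once. Let $\oo$ be $\Z$ with its usual absolute value, or $\F_p[u]$ with $|c|=p^{\deg c}$. Let $k$ be the fraction field of $\oo$ and $\widehat\oo$ its profinite completion. The completions of $k$ are denoted by $k_\nu$, where the place $\nu$ is $\infty$ or a prime $\pp$ of $\oo$.

\begin{definition}\label{def:character}
Let $K\supseteq k$ be an $n$-dependent field. A \emph{definable character} on $K$ is a homomorphism $\chi$ from $A^\times$ to an abelian group, written additively, of one of the following two kinds.
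\begin{itemize}
\item \emph{Global:} $A=K$, and $\ker\chi$ is definable.
\item \emph{Local:} $A=k+J$, where $J=\bigcap_i\MM_{w_i}$ for finitely many non-trivial valuations $w_i$ that are trivial on $k$. Moreover, $\chi(k^\times)=0$, and there is a definable $D\subseteq K$ with $D\cap(1+J)=\ker\chi\cap(1+J)$.
\end{itemize}
We call $\chi$ \emph{recurrent} if there is a finite set $C\subseteq\oo$ such that $\chi$ is not injective on any translate $s+C\subseteq A^\times$.
\end{definition}

In both cases $A$ is a local ring. The valuations $w_i$ need not be definable. Every character with finite image is recurrent, and so are the maps $L^\times\to L^\times/L^{\times\ell}$ in (R).

\section{Adelic Measurability}\label{sec:adelic}

In Sections~\ref{sec:adelic} to \ref{sec:continuity} we fix a recurrent definable character $\chi$ and a non-principal ultrafilter on $\N$. \emph{We replace $K$, $A$, $J$, the $w_i$ and $\chi$ by their ultrapowers without changing notation.} The ultrapowers of $\oo$ and $k$ are denoted by $\oo^*$ and $k^*$, so $k^*\subseteq A$. The words `finite', `infinite' and `infinitesimal', applied to elements of $k^*$, refer to the absolute value, and $\operatorname{st}$ is the standard part map to $k_\infty$. Degrees, numbers of variables and constants implicit in $O(\cdot)$ are standard.

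For $L\in\oo^*$, we set $[L]=\{c\in\oo^*\mid |c|\leq|L|\}$. Hyperfinite sets carry their Loeb counting measure, to which `almost all' and `almost surely' refer. We use Keisler's Fubini theorem for these measures (see \cite{Keisler}). An equation $\chi(a)=\chi(a')$ includes the assertion that $a$ and $a'$ are units of $A$. Note that a polynomial over $A$ with at least one unit coefficient takes unit values almost everywhere on a product of infinite boxes $[L]$. This is the Schwartz--Zippel bound in the residue field of $A$.

We say that a finite set $B\subseteq\oo$ is \emph{$r$-shattered} if for every $S\subseteq B$ there are $z,z'\in A[T]$ of degree at most $r$, with unit values on $B$, such that
\[S=\{b\in B\mid\chi(z(b))\neq\chi(z'(b))\}.\]

\begin{lemma}\label{lem:shatter}
For every $r\in\N$ there are arbitrarily large finite sets $B\subseteq\oo$ that are not $r$-shattered.
\end{lemma}

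\begin{proof}
The condition $\chi(z(b))=\chi(z'(b))$ on $b\in\oo^*$ is given by an instance of a formula depending only on $r$. This is clear in the global case. In the local case, let $\ol z,\ol z'\in k^*[T]$ be the reductions modulo $J$. The condition then says that $\ol z(b)\ol z'(b)\neq0$ and that $z(b)\ol z'(b)/(z'(b)\ol z(b))\in D$. Substitute $y_1+\cdots+y_n$ for $b$. By $n$-dependence, we can take $B=B_1+\cdots+B_n$ for any sufficiently large finite sets $B_i\subseteq\oo$ whose sums are all distinct.
\end{proof}

Let $\rho_1,\ldots,\rho_m\in\oo^*$ be infinite, and set
\[\Lambda=\{\lambda\in(\oo^*)^m\mid\lambda_i/\rho_i\text{ is finite for all }i\}.\]
Let $\mu$ be the $\sigma$-finite Loeb measure on $\Lambda$ obtained by giving each point the mass $1/|\rho_1\cdots\rho_m|$. The standard parts $\operatorname{st}(\lambda_i/\rho_i)$ and the residues of $\lambda$ modulo the non-zero elements of $\oo$ define an $\oo$-linear map
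\[\pi\colon\Lambda\to(k_\infty\times\widehat\oo)^m,\]
which sends $\mu$ to a Haar measure. The next proof uses the standard fact that quasirandom hypergraphs contain every finite pattern (see \cite{Gowers}, and \cite{CT} for the relation to $n$-dependence).

\begin{proposition}\label{prop:adelic}
For every definable $X\subseteq K^m$, the set $X\cap\Lambda$ agrees up to a null set with the preimage under $\pi$ of a Borel set.
\end{proposition}

\begin{proof}
Let $g$ be the density of $\pi_*(\mu|_X)$ with respect to $\pi_*\mu$. We have to show that $g\in\{0,1\}$ almost everywhere. Suppose not. By a \emph{cell} we mean the product of a cube in $k_\infty^m$ and a coset of an open subgroup of $\widehat\oo^m$. By the martingale convergence theorem, there is $0<\theta<1$ such that $|g-\theta|$ has arbitrarily small mean on suitable cells. Set $f=1_X-\theta$ and $r=2^{n+1}$.

Let $\eta>0$ and $t\in\N$. Choose a cell $\Omega$ on which $|g-\theta|$ has mean less than $\eta$. Choose sets $B_0,\ldots,B_n\subseteq\oo$ of size $t$ whose sums are all distinct, and let $B=B_0+\cdots+B_n$. For a cell $\Omega'$ around $0$, pick $(z_0,\ldots,z_{r-1})$ uniformly in $\pi^{-1}(\Omega\times(\Omega')^{r-1})\subseteq\Lambda^r$, and set $z(T)=\sum_jz_jT^j$. Translation is continuous in $L^1$. Hence, if $\Omega'$ is small enough, then
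\[\E\,|g(\pi z(b))-\theta|<\eta\quad\text{for all }b\in B.\]

Let $b_1,\ldots,b_r\in B$ be distinct. The tuple $(z(b_1),\ldots,z(b_r))$ is obtained from $(z_j)_j$ by a non-singular Vandermonde matrix over $\oo$. Membership in the image of this matrix is a congruence condition modulo its determinant. Therefore the tuple is uniformly distributed on $\pi^{-1}(\Omega'')$, where $\Omega''$ is the image of $\Omega\times(\Omega')^{r-1}$. For any bounded Borel set $\Omega''$, the functions $\prod_if(y_i)$ and $\prod_i(g(\pi y_i)-\theta)$ have the same integral over $\pi^{-1}(\Omega'')$: for product sets this follows from Fubini's theorem, and these generate the Borel sets. Thus
\begin{equation}\label{eq:moment}
\Big|\E\prod_{i=1}^rf(z(b_i))\Big|<\eta.
\end{equation}

Define $f_z$ on $B_0\times\cdots\times B_n$ by $f_z(b_0,\ldots,b_n)=f(z(b_0+\cdots+b_n))$. Its box norm is given by
\[\|f_z\|_\square^r=\E_{b_i^0,b_i^1\in B_i}\prod_{\omega\in\{0,1\}^{n+1}}f_z(b_0^{\omega_0},\ldots,b_n^{\omega_n})\geq0.\]
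By \eqref{eq:moment}, the expectation of this quantity over $z$ is at most $\eta+(n+1)/t$. Hence we can make $\|f_z\|_\square$ arbitrarily small by a suitable choice of $\eta$, $t$ and $z$.

Now let $h\in\N$, and pick $b_{i,1},\ldots,b_{i,h}\in B_i$ independently and uniformly. For $I\in\{1,\ldots,h\}^{n+1}$, write $b_I=(b_{0,I_0},\ldots,b_{n,I_n})$. By repeated use of the Cauchy--Schwarz inequality, any non-empty product of terms $f_z(b_I)$ with distinct $I$ has expectation at most $\|f_z\|_\square$ in absolute value. Expanding $1_X=\theta+f$, we see that each pattern of truth values of the statements $z(b_{0,I_0}+\cdots+b_{n,I_n})\in X$ occurs with probability at least
\[\min\{\theta,1-\theta\}^{h^{n+1}}-2^{h^{n+1}}\|f_z\|_\square.\]
This can be made positive for every $h$. So the formula $z(y_0+\cdots+y_n)\in X$, with $y_0$ and the coefficients of $z$ as its first group of variables, is not $n$-dependent. This is a contradiction.
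\end{proof}

An internal random element of $\Lambda$ has \emph{bounded density} if it takes each value with probability $O(1/|\rho_1\cdots\rho_m|)$. It then avoids any given null set almost surely.

\begin{corollary}\label{cor:coupling}
Let $x\in A^m$ have at least one unit coordinate. Let $\lambda$ and $\lambda'$ be internal random elements of $\Lambda$ on the same probability space, both of bounded density, with $\pi\lambda=\pi\lambda'$. Then $\chi(\lambda\cdot x)=\chi(\lambda'\cdot x)$ almost surely.
\end{corollary}

\begin{proof}
For $\alpha,\beta\in\Lambda$, write $\alpha\sim\beta$ if $\chi(\alpha\cdot x)=\chi(\beta\cdot x)$. As in Lemma~\ref{lem:shatter}, this relation is the trace of a definable set. By Proposition~\ref{prop:adelic}, there is a Borel set $E$ such that $\alpha\sim\beta$ is equivalent to $(\pi\alpha,\pi\beta)\in E$ for almost all $(\alpha,\beta)$.

We claim that the class of almost every $\alpha$ has positive measure. Otherwise there is a bounded Borel set $Z$ of positive measure over which all fibres of $E$ are null. Let $C$ witness recurrence. Pick $(\alpha,\beta)$ uniformly in $\pi^{-1}(Z\times\Omega')$, for a cell $\Omega'$ around $0$. If $\Omega'$ is small enough, then with positive probability $\pi(\alpha+c\beta)\in Z$ for all $c\in C$. For $c\neq c'$, the law of $(\alpha+c\beta,\alpha+c'\beta)$ is absolutely continuous. Hence, almost surely on this event, the elements $(\alpha+c\beta)\cdot x$ are units with distinct values of $\chi$. Then $s=(\alpha\cdot x)/(\beta\cdot x)$ contradicts recurrence, which proves the claim.

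By Fubini's theorem and $\pi\lambda=\pi\lambda'$, almost surely the classes of $\lambda$ and $\lambda'$ agree up to a null set. As they have positive measure, they meet, and so $\lambda\sim\lambda'$.
\end{proof}

\section{Random Forms}\label{sec:forms}

Products of linear forms make up a null set among all forms of a given degree, so Corollary~\ref{cor:coupling} says nothing about them. We reach them by a second use of $n$-dependence.

From now on, we fix an infinite $M\in\oo^*$. Consider finitely many blocks of variables, and let $\PP$ be the corresponding product of projective spaces. A \emph{form} is a polynomial that is homogeneous in each block. Zeros of forms are always taken in $\PP$ over an algebraic closure of the field of coefficients. By the Nullstellensatz and compactness, we have the following.
\begin{itemize}
\item[(N)] Given $e$ and a multidegree, there is $d\in\N$ with this property: over any field, forms $F_1,\ldots,F_e$ of that multidegree have no common zero if and only if the map $(\lambda_i)_i\mapsto\sum_i\lambda_iF_i$, defined on forms $\lambda_i$ of degree $d$ in each block, is onto the forms of the resulting multidegree.
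\end{itemize}

Assign to each variable a non-zero \emph{weight} in $\oo^*$ of absolute value at most $|M|^2$. The weight of a monomial is the product of the weights of its factors. A form $G$ over $\oo^*$ is \emph{bounded} if each coefficient, divided by the weight of its monomial, is finite. The standard parts of these quotients are then the coefficients of a form $G_\infty$ over $k_\infty$. For a prime $\pp$ of $\oo$, let $G_\pp$ be the form over $k_\pp$ obtained by reducing $G$ modulo all standard powers of $\pp$.

We call an internal random bounded form $G$ \emph{spread} if the following hold:
\begin{enumerate}[(a)]
\item For every place $\nu$ of $k$ and every point $P$ of $\PP$ over the algebraic closure of $k_\nu$, we have $G_\nu(P)\neq0$ almost surely.
\item For every prime $\pp$ of $\oo^*$ and every point $P$ of $\PP$ over the internal algebraic closure of $\oo^*/\pp$, the internal probability that $G(P)=0$ is $O(1/\min\{|\pp|,|M|^{1/2}\})$, uniformly in $\pp$ and $P$.
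\end{enumerate}

The next lemma is a crude version of Ekedahl's sieve \cite{Ekedahl}.

\begin{lemma}\label{lem:sieve}
Let $(G,G')$ be a random pair of spread forms of the same multidegree. There is $r\in\N$ such that for any $r+1$ independent copies of this pair, and any choice of one form from each copy, the following hold almost surely:
\begin{enumerate}[(i)]
\item For every place $\nu$, the chosen forms have no common zero over $k_\nu$.
\item They have no common zero modulo any prime of $\oo^*$, with the exception of finitely many standard primes.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $m=\dim\PP$, and intersect the zero sets one at a time. A form lowers the dimension of a non-empty closed set if it is non-zero at a chosen point of each irreducible component. So by (a), almost surely the first $m+1$ forms have no common zero over any $k_\nu$. This gives (i) for all $r\geq m$.

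In particular, taking $\nu=\infty$, the matrix in (N) for these $m+1$ forms almost surely has a non-zero maximal minor. This minor lies in $\oo^*$ and has absolute value at most $|M|^c$, where $c\in\N$ does not depend on $r$. Hence there is no common zero modulo primes with $|\pp|>|M|^c$.

If all $r+1$ forms have a common zero modulo $\pp$, then at least $r+1-m$ of them fail to lower the dimension. The number of components at each step is bounded by B\'ezout's theorem. So by (b), this has probability $O(\min\{|\pp|,|M|^{1/2}\}^{-(r+1-m)})$. Choose $r$ with $r+1-m>2c$. For $q\in\N$, the sum of these probabilities over $q<|\pp|\leq|M|^c$ is
\[O\Big(\sum_{|\pp|>q}|\pp|^{-2}+|M|^{c-(r+1-m)/2}\Big).\]
Its standard part tends to $0$ as $q\to\infty$, which proves (ii).
\end{proof}

\begin{proposition}\label{prop:forms}
Let $(G,G')$ be a random pair of spread forms of the same multidegree with $G_\nu=G'_\nu$ for all places $\nu$. Let $x$ assign elements of $A$ to the variables, with a unit in each block. If $G(x)$ and $G'(x)$ are almost surely units, then $\chi(G(x))=\chi(G'(x))$ almost surely.
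\end{proposition}

\begin{proof}
Suppose not. Let $r$ be as in Lemma~\ref{lem:sieve}, and let $B\subseteq\oo$ be finite with more than $r+1$ elements. We show that $B$ is $r$-shattered, contradicting Lemma~\ref{lem:shatter}.

Take independent copies $(G_b,G'_b)$ for $b\in B$. For $S\subseteq B$, let $G_b^S=G'_b$ if $b\in S$, and $G_b^S=G_b$ otherwise. We fix an outcome for which $G_b(x)$ and $G'_b(x)$ are units with different values of $\chi$ for all $b$, and for which the conclusions of Lemma~\ref{lem:sieve} hold for every $S$ and any $r+1$ of the $G_b^S$. Such outcomes have positive probability.

Given forms $\lambda_I$ over $\oo^*$, indexed by the $r$-element subsets $I\subseteq B$, set
\[z^S(T)=\sum_I\lambda_I\prod_{j\in I}(T-j)\prod_{j\in B\setminus I}G_j^S.\]
This has degree at most $r$ in $T$. For $b\in B$, we have
\begin{equation}\label{eq:factor}
z^S(b)=G_b^S\,Q_b^S,\quad\text{where}\quad Q_b^S=\sum_{I\not\ni b}\lambda_I\prod_{j\in I}(b-j)\prod_{j\in B\setminus(I\cup\{b\})}G_j^S.
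\end{equation}
If at most $r$ of the $G_j^S$ vanish at a point, then one of the last products in \eqref{eq:factor} is non-zero there. By (N), we can thus choose a common multidegree for the $\lambda_I$ such that each linear map $\Phi\colon(\lambda_I)_I\mapsto Q_b^S$ becomes surjective over every $k_\nu$, and modulo all primes of $\oo^*$ other than finitely many standard ones. At each exceptional prime, some maximal minor of $\Phi$ has standard valuation. Hence the cokernel of $\Phi$ over $\oo^*$ has standard finite order.

Let $\rho\in\oo^*$ be infinite. Pick the coefficient of each monomial of weight $w$ in each $\lambda_I$ independently and uniformly in $[\rho w]$. Then the coefficient vector of $Q_b^S$ lies in the space $\Lambda$ formed with the numbers $\rho w$, where $w$ runs through the weights of its monomials. Since $G_\nu=G'_\nu$ for all $\nu$, the image $\pi(Q_b^S)$ does not depend on $S$.

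We claim that $Q_b^S$ has bounded density if $\rho$ is large enough. Choose a basis of the source lattice of $\Phi$ that extends a basis of $\ker\Phi$, and let $\Delta$ be its fundamental parallelepiped over the ultrapower of $k_\infty$. Normalise volumes so that the source and target lattices have covolume $1$. The volume of $\Phi(\Delta)$ is then the order of the cokernel. For large $\rho$, the set $\Delta$ lies in the box from which $(\lambda_I)_I$ is drawn. So the number of lattice points in this box with a given image $Q$ is at most the volume of the part of the doubled box that maps into $Q+\Phi(\Delta)$. After rescaling all coordinates by their weights, $\Phi$ has finite entries and surjective standard part. Therefore this part takes up a proportion $O(1/\prod_w|\rho w|)$ of the box, as claimed.

Now apply Corollary~\ref{cor:coupling} to the tuple of values of the monomials at $x$. Almost surely $\chi(Q_b^S(x))=\chi(Q_b^\emptyset(x))$ for all $b$ and $S$. By \eqref{eq:factor}, the polynomials obtained from $z^S$ and $z^\emptyset$ by evaluation at $x$ have different values of $\chi$ exactly at the points of $S$.
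\end{proof}

\section{Automatic Continuity}\label{sec:continuity}

We now build a ring of elements that $\chi$ regards as bounded. Call $L\in\oo^*$ a \emph{scale} if $\log|L|/\log|M|$ has standard part $1$. For $t\in\oo^*$, write $t\ll L$ if $t/L$ is infinitesimal and $t$ is divisible by every non-zero element of $\oo$. Let $R$ be the set of all $y\in A$ such that for all $z\in A$, all scales $L$ and all $t\ll L$, we have
\[\chi(z+c+ty)=\chi(z+c)\quad\text{for almost all }c\in[L].\]

Call a non-zero $\kappa\in\oo^*$ a \emph{modulus} if $|\kappa|\leq\log|M|$ and $\kappa$ is divisible by every non-zero element of $\oo$. Given finitely many pairs $t\ll L$, overspill provides a modulus $\kappa$ with $\kappa^2\mid t$ and $|\kappa^2t|\leq|L|$ for each of them. The integer part $L'$ of $L/\kappa^2$ is then a scale, and
\begin{equation}\label{eq:modulus}
t/\kappa\ll L'\quad\text{and}\quad\kappa d\ll L\text{ for all }d\in[L'].
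\end{equation}

\begin{lemma}\label{lem:ring}
$R$ is a $k$-subalgebra of $A$.
\end{lemma}

\begin{proof}
It is immediate from the definition that $R$ is a $k$-subspace. To see that $1\in R$, apply Proposition~\ref{prop:forms} to $G=Z+cW$ and $G'=Z+(c+t)W$ at the point $(z,1)$, where $Z$ has weight $1$ and $W$ has weight $L$.

Let $y,y'\in R$. To prove $yy'\in R$, we may assume that $y$ is a unit of $A$, replacing it by $y+1$ otherwise. Given $z$, $L$ and $t$, choose $\kappa$ and $L'$ as in \eqref{eq:modulus}. For almost all $(c,d)\in[L]\times[L']$, we have
\[\chi(z+c+tyy')=\chi(z+c+\kappa dy+tyy')=\chi(z+c+\kappa dy)=\chi(z+c).\]
Indeed, the outer equalities hold for every $d$ and almost all $c$, as $y\in R$. The middle one holds for every $c$ and almost all $d$: divide both arguments by $\kappa y$, and use $y'\in R$ with $t/\kappa\ll L'$.
\end{proof}

\begin{lemma}\label{lem:exact}
Let $\kappa$ be a modulus and let $1+a\in A^\times$. If $a$ and $a'=a/(1+a)$ both lie in $\kappa R\cap\kappa^{-1}R$, then $\chi(1+a)=0$.
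\end{lemma}

\begin{proof}
Let $d\in\oo^*$ with $|d|\leq2|M|$, and write $d=d_1\kappa^2+d_0$ with $|d_0|<|\kappa|^2$. Then $da=(d_1\kappa)(\kappa a)+(d_0\kappa)(a/\kappa)$, where $d_1\kappa\ll M$ and $d_0\kappa\ll M$. Hence $\chi(c+da)=\chi(c)$ for almost all $c\in[M]$, and the same holds for $a'$. For almost all $(c,d)\in[M]^2$, we thus obtain
\[\chi(c)=\chi(c+(c+d)a)=\chi\big((1+a)(c+da')\big)=\chi(1+a)+\chi(c).\qedhere\]
\end{proof}

The main point is that $R$ is large. If it were not, we could interpolate between the witnesses of this failure and shatter a finite set.

\begin{proposition}\label{prop:breadth}
There is a finite set $B'\subseteq\oo$ such that for every $s\in A$ there is $b\in B'$ with $s\neq b$ and $1/(s-b)\in R$.
\end{proposition}

\begin{proof}
Let $B\subseteq\oo$ be a set of size $N\geq2$ that is not $1$-shattered, and let $B'$ be the union of $B$ and a disjoint translate of $B$. At most one $b\in\oo$ makes $s-b$ a non-unit of $A$. After translating $s$, we may thus assume that $y_b=1/(s-b)$ lies in $A$ for all $b\in B$. Assume, for a contradiction, that no $y_b$ lies in $R$, and let $z_b$, $L_b$ and $t_b$ witness this.

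\smallskip
\textbf{Step 1:} \emph{Random witnesses.} Choose a modulus $\kappa$ and scales $L'_b$ as in \eqref{eq:modulus}. Pick $c_b\in[L_b]$ and $\tau_b\in[L'_b]$ independently and uniformly. With positive probability, $\chi(z_b+c_b+\kappa\tau_by_b)$ differs from $\chi(z_b+c_b)$ or from $\chi(z_b+c_b+t_by_b)$. Translation by $t_b/\kappa$ preserves the Loeb law of $\tau_b$. So, after replacing $z_b$ by $z_b+t_by_b$ if necessary, and writing $g_b=z_b+c_b$, the event
\begin{equation}\label{eq:witness}
\chi(g_b+\kappa\tau_by_b)\neq\chi(g_b)
\end{equation}
has positive probability. By independence, these events hold simultaneously for all $b\in B$ with positive probability.

\smallskip
\textbf{Step 2:} \emph{Interpolation.} Let $h\in\oo^*[T]$ have degree less than $N$, with further independent uniform coefficients in $[M^{N-1}]$. Let $e_j\in k[T]$, for $j\in B$, be the Lagrange polynomials of $B$. For $S\subseteq B$, set
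\[s_S=s+\sum_{j\in S}\frac{\kappa\tau_j\,h(j)\,e_j(s)}{g_j\,h(s)}.\]
This is almost surely an element of $A$. For $b\in B$, the quotient
\[q_{jb}=\frac{h(j)e_j-\delta_{jb}h}{T-b},\]
with $\delta_{jb}$ the Kronecker symbol, is a polynomial whose coefficients are $k$-linear in those of $h$. Fix $S$ and $b$, and let $\varepsilon=1$ if $b\in S$ and $\varepsilon=0$ otherwise. Then
\begin{equation}\label{eq:ratio}
\frac{s_S-b}{s-b}=1+\varepsilon\frac{\kappa\tau_by_b}{g_b}+\sum_{j\in S}\frac{\kappa\tau_j\,q_{jb}(s)}{g_j\,h(s)}.
\end{equation}

\smallskip
\textbf{Step 3:} \emph{The sum in \eqref{eq:ratio} does not affect $\chi$.} Take a block $(T_0,T_1)$ with weights $(M,M)$ and values $(1,s)$, and homogenise $h$ and the $q_{jb}$ to degree $N-1$ in this block. For each $j\in B$, take a block $(Z_j,W_j)$ with weights $(1,L_j)$ and values $(z_j,1)$. If $\varepsilon=1$, add to the block of $b$ a variable $Y$ with weight $L'_b$ and value $\kappa y_b$. Let $x$ be the tuple of these values. With $H_j=Z_j+c_jW_j$, set
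\[G=h\cdot(H_b+\varepsilon\tau_bY)\prod_{j\neq b}H_j,\qquad G'=G+\sum_{j\in S}\kappa\tau_j\,q_{jb}\,W_j\prod_{i\neq j}H_i.\]
The factor $\kappa$ clears the standard denominators in the $q_{jb}$. So $G$ and $G'$ are bounded forms over $\oo^*$, and they agree modulo every non-zero element of $\oo$. As $\kappa\tau_j/L_j$ is infinitesimal, also $G_\infty=G'_\infty$.

We check that both forms are spread. At any point $P$ of $\PP$, over any field, $G(P)$ is a product of non-zero affine functions of the random parameters. The images of the parameters in $k_\nu$, rescaled if $\nu=\infty$, are independent and non-atomic. This gives (a). Modulo a prime of $\oo^*$, the value $G'(P)$ is a non-zero polynomial in the parameters as well. Indeed, if $Z_b$ and $W_b$ both vanish at $P$, then $G'(P)=G(P)$. Otherwise, setting all $\tau_j$ equal to $0$ leaves the non-zero polynomial $h(P)\prod_jH_j(P)$. Each parameter lies in a given class modulo $\pp$ with probability $O(1/\min\{|\pp|,|M|^{1/2}\})$, so (b) follows from the Schwartz--Zippel bound. Setting all $\tau_j$ equal to $0$ also shows that $G(x)$ and $G'(x)$ are almost surely units.

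By Proposition~\ref{prop:forms}, almost surely $\chi(G'(x))=\chi(G(x))$. Dividing by $h(s)\prod_jg_j$ and using \eqref{eq:ratio}, we obtain
\[\chi(s_S-b)-\chi(s-b)=\varepsilon\big(\chi(g_b+\kappa\tau_by_b)-\chi(g_b)\big).\]
Choose an outcome for which this and \eqref{eq:witness} hold for all $S$ and $b$. The polynomials $s_S-T$ and $s-T$ then show that $B$ is $1$-shattered, a contradiction.
\end{proof}

In the global case, the property in Proposition~\ref{prop:breadth} is the criterion by which Johnson \cite{JohnsonIII} recognises finite intersections of valuation rings. We give the argument, since we also need the local case.

\begin{theorem}[Automatic Continuity]\label{thm:continuity}
Let $\chi$ be a non-trivial recurrent definable character on an $n$-dependent field. After passing to a non-principal ultrapower over $\N$, there are non-trivial valuations $v_1,\ldots,v_m$, all trivial on $k$, and a $(v_1,\ldots,v_m)$-neighbourhood $U$ such that $\chi$ vanishes on $1+U$.
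\end{theorem}

\begin{proof}
The ring $R$ has only finitely many maximal ideals. Otherwise the Chinese Remainder Theorem would give $s\in R$ such that each $s-b$ with $b\in B'$ lies in a maximal ideal, contrary to Proposition~\ref{prop:breadth}. Let $\nn$ be a maximal ideal, and consider $R_\nn\subseteq K$. If $1/(s-b)\in R_\nn$ for some $b\in k$, then, according to whether or not this element is a unit,
\begin{equation}\label{eq:comparable}
s\in R_\nn\quad\text{or}\quad s^{-1}\in\nn R_\nn.
\end{equation}
Thus \eqref{eq:comparable} holds for all $s\in A$. In the global case, $R_\nn$ is therefore a valuation ring of $K$.

In the local case, we claim that $R_\nn$ is a valuation ring of $K$ or that $J\subseteq\nn R_\nn$. Suppose that the latter fails. By \eqref{eq:comparable}, there is a non-zero $j\in J$ with $1/j=r_1/r_2$ for some $r_1\in R$ and $r_2\in R\setminus\nn$. Let $\OO=\bigcap_i\OO_{w_i}$, which contains $A$ and has $J$ as an ideal. For $s\in\OO$, we have $sr_2=sjr_1\in J$, so \eqref{eq:comparable} holds for $s$. For arbitrary $s\in K$, choose $b\in k$ with $1/(s-b)\in\OO$. Then $s-b$ or its inverse lies in $R_\nn$, and \eqref{eq:comparable} holds for $s$ again. This proves the claim.

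If $R_\nn=K$ for some $\nn$, then $R=K$, and $\chi$ is trivial by Lemma~\ref{lem:exact}. Hence the valuation rings among the $R_\nn$ are non-trivial. Let $v_1,\ldots,v_m$ be the corresponding valuations, together with the $w_i$ in the local case. The Jacobson radical $U_0=\bigcap_\nn\nn R_\nn$ of $R$ contains $\bigcap_i\MM_{v_i}$. For a modulus $\kappa$, the set
\[U=U_0\cap\kappa U_0\cap\kappa^{-1}U_0\]
is thus a $(v_1,\ldots,v_m)$-neighbourhood. For $a\in U$, the element $1+a$ is a unit of $R$, and Lemma~\ref{lem:exact} gives $\chi(1+a)=0$.
\end{proof}

\section{Independent Valuations}\label{sec:independent}

From here on, $K$ no longer denotes a fixed ultrapower. Our aim is to reduce the number of valuations in Theorem~\ref{thm:continuity} to one. Comparing a root at two valuations is a familiar source of the independence property in existentially closed multi-valued fields (cf.\ \cite[Section~3]{CH}). Here we regard this comparison as a local character. Automatic continuity then takes the place of existential closedness.

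\begin{proposition}\label{prop:sign}
Let $K$ be an $n$-dependent field containing a primitive $\ell$-th root of unity $\zeta$, where $\ell\neq\ch K$ is prime. Let $v_1,\ldots,v_m$, with $m\geq2$, be pairwise independent non-trivial valuations such that $K^{\times\ell}-1$ is a $(v_1,\ldots,v_m)$-neighbourhood. Then there is no definable $(v_1,\ldots,v_m)$-neighbourhood on which both $v_1$ and $v_2$ are bounded below.
\end{proposition}

\begin{proof}
Suppose that $U$ is such a neighbourhood, and let $\mu_\ell=\langle\zeta\rangle$. After rescaling $U$, we may assume that
\begin{equation}\label{eq:small}
v_i(x)>v_i(\xi-1)\quad\text{for all }x\in U,\ \xi\in\mu_\ell\setminus\{1\}\text{ and }i\in\{1,2\}.
\end{equation}
As $K$ has a non-trivial valuation, it contains a copy of $k$. Let $K_1$ be a $|K|^+$-saturated elementary extension of $(K,v_1,\ldots,v_m)$. Let $w_i$ be the finest coarsening of $v_i$ on $K_1$ that is trivial on $K$. The $w_i$ are non-trivial and pairwise independent. For $J=\bigcap_i\MM_{w_i}$, we have $J\subseteq U(K_1)$ and $1+J\subseteq K_1^{\times\ell}$.

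If $y^\ell\in1+J$, then there are unique $\xi_i\in\mu_\ell$ with $y\equiv\xi_i$ modulo $\MM_{w_i}$. The rule $\chi(y^\ell)=\xi_2/\xi_1$ gives a well-defined homomorphism $1+J\to\mu_\ell$, which is non-trivial by approximation. Extend it to $(k+J)^\times$ trivially on $k^\times$.

For each $\xi\in\mu_\ell^m$ with $\xi_1=\xi_2=1$, choose $y_\xi\in K_1$ with $y_\xi\equiv\xi_i$ modulo $\MM_{w_i}$ for all $i$. Set
\[D=\Big\{y^\ell\ \Big|\ y\in\bigcup_\xi\big(y_\xi+U(K_1)\big)\Big\}.\]
This set is definable in the original language of $K$. By \eqref{eq:small} and $J\subseteq U(K_1)$, it meets $1+J$ exactly in the kernel of $\chi$. Hence $\chi$ is a local definable character with finite image.

By Theorem~\ref{thm:continuity}, in an ultrapower of $K_1$ the character $\chi$ is trivial near $1$ with respect to finitely many valuations. We may take these to be pairwise independent and to include the $w_i$. Choose $y$ close to $\zeta$ for $w_2$ and close to $1$ for all the others. Then $y^\ell$ is close to $1$ for all of them, but $\chi(y^\ell)=\zeta$. This is a contradiction.
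\end{proof}

\begin{corollary}\label{cor:independent}
An $n$-dependent field satisfying \textup{(R)} does not admit two independent non-trivial definable valuations.
\end{corollary}

\begin{proof}
Suppose that $v_1$ and $v_2$ are such valuations on $K$. If $K^\times\neq K^{\times2}$, apply Theorem~\ref{thm:continuity} to $K^\times\to K^\times/K^{\times2}$. In either case, after passing to an ultrapower, we can extend $v_1,v_2$ to a list of pairwise independent valuations for which $K^{\times2}-1$ is a neighbourhood. The set $\OO_{v_1}\cap\OO_{v_2}$ now contradicts Proposition~\ref{prop:sign} for $\ell=2$.
\end{proof}

\begin{theorem}\label{thm:existence}
Let $K$ be an infinite $n$-dependent field and let $\ell\neq\ch K$ be prime. Suppose that $K$ contains a primitive $\ell$-th root of unity, and $\sqrt{-1}$ if $\ell=2$, and that $K^\times\neq K^{\times\ell}$. Suppose further that $\chi\colon K^\times\to K^\times/K^{\times\ell}$ has finite image, or that $\ch K=0$ and $\chi$ is recurrent. Then $K$ admits a non-trivial $\emptyset$-$\Lr$-definable valuation.
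\end{theorem}

\begin{proof}
We may replace $K$ by elementary extensions, so we may assume that $k\subseteq K$. By Theorem~\ref{thm:continuity}, we may further assume that there are non-trivial valuations $v_1,\ldots,v_m$, trivial on $k$, and values $\gamma_j$ such that
\[\chi(1+x)=0\quad\text{whenever }v_j(x)>\gamma_j\text{ for all }j.\]
Choose $m\geq1$ minimal. Then the $v_j$ are pairwise independent.

Suppose that $m\geq2$, and let $i\in\{1,2\}$. By minimality, there is $a\in K^\times$ with $\chi(a)\neq0$ and $v_j(a-1)>\gamma_j$ for all $j\neq i$. Let $C\subseteq k^\times$ have $m$ elements, and consider the definable set
\[U_i=\Big\{x\in K\setminus(-C)\ \Big|\ \frac{x+ca}{x+c}\notin K^{\times\ell}\text{ for all }c\in C\Big\}.\]
It is a $(v_1,\ldots,v_m)$-neighbourhood, since $\chi$ is constant near $a$. Now let $x\in K$ with $v_i(x)<\min\{0,v_i(a-1)-\gamma_i\}$. For each $j\neq i$, at most one $c\in C$ satisfies $v_j(x+c)>0$. So there is $c\in C$ with $v_j(x+c)\leq0$ for all $j\neq i$, and then
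\[\frac{x+ca}{x+c}=1+\frac{c(a-1)}{x+c}\in K^{\times\ell}.\]
Thus $v_i$ is bounded below on $U_i$, and $U_1\cap U_2$ contradicts Proposition~\ref{prop:sign}.

Hence $m=1$. In a $|K|^+$-saturated elementary extension of $(K,v_1)$, let $w$ be the finest coarsening of $v_1$ that is trivial on $K$. Then $w$ is non-trivial, its residue characteristic is not $\ell$, and $1+\MM_w$ consists of $\ell$-th powers. We conclude by Fact~\ref{fact:def}~\eqref{fact:def:1}.
\end{proof}

\section{Henselian Valuations}\label{sec:henselian}

We can now prove the main theorem. The reduction of henselianity to a statement about two independent valuations follows the pattern of \cite{HHJ} and \cite[Section~3]{CH}, which goes back to Johnson.

\begin{theorem}\label{thm:main}
Let $K$ be an infinite $n$-dependent field, possibly with additional structure, satisfying \textup{(S)} or \textup{(R)}. Then the following hold:
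\begin{enumerate}[(i)]
\item\label{thm:main:1} Every definable valuation on $K$ is henselian.
\item\label{thm:main:2} $K$ is separably closed, is real closed or admits a non-trivial $\Lr$-definable henselian valuation.
\item\label{thm:main:3} If $K$ is formally real, then it is almost real closed.
\item\label{thm:main:4} If $K$ satisfies \textup{(S)}, then it admits a henselian valuation with finite, separably closed or real closed residue field, and it is NIP as a pure field.
\end{enumerate}
\end{theorem}

\begin{proof}
Finite extensions of $K$ are interpretable in $K$. We equip them with the induced structure, so that they are $n$-dependent.

\eqref{thm:main:1} Suppose that a definable valuation $v$ has distinct prolongations $v_1$ and $v_2$ to a finite Galois extension $L$. The integral closure of $\OO_v$ in $L$ is definable by means of characteristic polynomials. It is semilocal, so its maximal ideals are definable from its Jacobson radical and suitable parameters. Hence its localisations $\OO_{v_1}$ and $\OO_{v_2}$ are definable. So is the finest common coarsening $w$ of $v_1$ and $v_2$, whose valuation ring is $\{xy\mid x\in\OO_{v_1},\,y\in\OO_{v_2}\}$.

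As $v_1$ and $v_2$ are incomparable, they induce independent non-trivial definable valuations on the $n$-dependent field $Lw$. If $\ch Lw>0$, this contradicts Fact~\ref{fact:ndep}~\eqref{fact:ndep:2}. Otherwise $Lw$ satisfies (R) by Lemma~\ref{lem:residue}, and we contradict Corollary~\ref{cor:independent}.

\eqref{thm:main:2} Suppose that $K$ is neither separably closed nor real closed. Then $K(\sqrt{-1})$ is not separably closed. So some finite separable extension $L$ of $K(\sqrt{-1})$ has a cyclic extension of prime degree $\ell$. By Fact~\ref{fact:ndep}~\eqref{fact:ndep:1}, we have $\ell\neq\ch K$. Adjoining a primitive $\ell$-th root of unity has degree prime to $\ell$, so we may assume that $L$ contains one. Then $L^\times\neq L^{\times\ell}$, and Theorem~\ref{thm:existence} gives a non-trivial $\Lr$-definable valuation on $L$. Its restriction to $K$ is non-trivial and $\Lr$-definable, and it is henselian by \eqref{thm:main:1}.

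\eqref{thm:main:3} and \eqref{thm:main:4}. Let $v_K$ be the canonical henselian valuation. If $K$ satisfies (S), then so does $Kv_K$ by Lemma~\ref{lem:residue}. If $K$ is formally real, then $Kv_K$ is formally real, and it satisfies (R) by the same lemma.

In either case, suppose that $Kv_K$ is infinite and neither separably closed nor real closed. Then $v_K$ is the finest henselian valuation on $K$. By Fact~\ref{fact:def}~\eqref{fact:def:2}, it has a definable refinement. This refinement is henselian by \eqref{thm:main:1}, so it equals $v_K$. Hence $Kv_K$ is interpretable in $K$ and thus $n$-dependent. By \eqref{thm:main:2}, it admits a non-trivial henselian valuation. Composing with $v_K$ gives a strictly finer henselian valuation on $K$, a contradiction.

So $Kv_K$ is finite, separably closed or real closed. This proves \eqref{thm:main:3} and the first part of \eqref{thm:main:4}. All of these fields are NIP, and the second part follows from Fact~\ref{fact:ndep}~\eqref{fact:ndep:3}.
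\end{proof}

\begin{remark}\label{rmk:necessary}
Let $K$ have characteristic $0$ and a henselian valuation whose residue field is algebraically closed, real closed or of positive characteristic. This covers every field of characteristic $0$ in the conjectured classification of NIP fields \cite[Theorem~7.1]{AJ}. Then $K$ satisfies (R). As the assumption passes to finite extensions, it suffices to consider $L=K$.

If the residue characteristic is $0$, then the units fall into at most two classes modulo $\ell$-th powers. Three of $s+1,\ldots,s+4$ have the same value, so $N=4$ works. If the residue characteristic is $p>0$, then $v(s+j)\leq0$ for some $j\in\{1,2\}$. By Hensel's Lemma, $(s+j+p^3)/(s+j)$ is an $\ell$-th power, so $N=p^3+2$ works.
\end{remark}

\begin{corollary}\label{cor:real}
A formally real field is almost real closed if and only if it satisfies \textup{(R)} and is $n$-dependent as a pure field for some $n$. In particular, let $(K,<)$ be an $n$-dependent ordered field satisfying \textup{(R)}, for instance one with small absolute Galois group. Then every $\Lor$-definable valuation on $K$ is henselian and $\Lr$-definable, and $K$ is real closed if it is archimedean.
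\end{corollary}

\begin{proof}
Almost real closed fields are NIP by \cite[Theorem~5.1]{AJ} and satisfy (R) by Remark~\ref{rmk:necessary}. The converse is Theorem~\ref{thm:main}~\eqref{thm:main:3}. The statement on definable valuations now follows from \cite[Theorem~5.2]{DJKK}. Finally, henselian valuations are convex, so on an archimedean field they are trivial.
\end{proof}

We close with two further cases raised in the introduction of \cite{CH}. The first concerns expansions by a valuation. For the second, Chernikov and Hempel observed that it would follow from the conjecture that supersimple fields are PAC.

\begin{corollary}\label{cor:final}
\begin{enumerate}[(i)]
\item Every $n$-dependent pure valued field with small absolute Galois group is NIP.
\item Every infinite supersimple $n$-dependent field is algebraically closed.
\end{enumerate}
\end{corollary}

\begin{proof}
(i) We may assume that the field is infinite. The valuation is henselian by Theorem~\ref{thm:main}~\eqref{thm:main:1}. The residue field is $n$-dependent and satisfies (S), so it is NIP by Theorem~\ref{thm:main}~\eqref{thm:main:4}. Now apply Fact~\ref{fact:ndep}~\eqref{fact:ndep:3}.

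(ii) A supersimple field is perfect and has small absolute Galois group \cite{PP}. It defines neither an ordering nor a non-trivial valuation, as either would give the strict order property. The claim follows from Theorem~\ref{thm:main}~\eqref{thm:main:2}.
\end{proof}

\end{document}
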